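\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SDIT}{\textup{SDIT}}
\DeclareMathOperator{\mlt}{mlt}
\DeclareMathOperator{\gcr}{gcr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\col}{col}

\title[Likelihood thresholds and polynomial identities]{Maximum likelihood thresholds of Gaussian graphical models and polynomial identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

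\begin{document}

\begin{abstract}
We study the complexity of finding the number of observations that a Gaussian graphical model needs for its maximum likelihood estimator to exist almost surely. We show that deciding whether five observations suffice for an undirected graph is at least as hard as deciding whether a symbolic determinant vanishes identically. An efficiently checkable description of these graphs would therefore imply superpolynomial circuit lower bounds. For the generic completion rank we determine the complexity exactly. It follows that generic rigidity of graphs in any fixed dimension $d\geq 4$ is equivalent to identity testing for symbolic determinants. For chain graphs with flags we show that computing the threshold is NP-hard. The main step is a construction that makes a framework with generic vertices use the same number arbitrarily often.
\end{abstract}

\maketitle

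\section{Introduction}

Before using an estimator one needs to know how many observations make it exist. For equivariant estimators in Gaussian graphical models this was settled by Draisma, Kuhnt and Zwiernik \cite{DKZ}, and for chain graphs without flags by Draisma and Zwiernik \cite{DZ}. Their answer is read off from the inclusions between neighbourhoods of vertices. It gives a lower bound for the maximum likelihood estimator (MLE), for which the question goes back to Dempster \cite{Dempster}. There is a graphical formula for path diagrams \cite{DFKP}. For undirected graphs there are bounds and special cases \cite{Buhl,Uhler,GS,BS,Betal}, and the complexity of the problem is recorded as open in \cite{Betal}. In the present paper we show that this problem contains polynomial identity testing for determinants.

Let $G=(V,E)$ be an undirected graph. Let $L_G$ be the space of symmetric $V\times V$ matrices $K$ with $K_{vw}=0$ for all distinct non-adjacent $v,w$. The Gaussian graphical model of $G$ consists of the centred normal distributions whose concentration matrix lies in $L_G$. A sample of size $n$ is a matrix $X\in\R^{V\times n}$, whose rows we denote by $x_v\in\R^n$. A \emph{stress} of $G$ at $X$ is a matrix in
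\[
S(G)\;:=\;\{K\in L_G:\ KX=0\}.
\]
The MLE exists if and only if the likelihood is bounded, and this holds if and only if $G$ has no non-zero positive semidefinite stress at $X$. The \emph{maximum likelihood threshold} $\mlt(G)$ is the least $n$ for which this is true for almost all $X$. The \emph{generic completion rank} $\gcr(G)$ is the least $n$ for which $S(G)=0$ for almost all $X$. We refer to \cite[Section 1]{BS} for these formulations. They make Uhler's bound $\mlt(G)\leq\gcr(G)$ from \cite{Uhler} evident.

\begin{rem}\label{rem:GS}
Gross and Sullivant \cite{GS} proved that $\gcr(G)\leq d+1$ if and only if $G$ is independent in the generic rigidity matroid of $\R^d$. They also showed that $\gcr(G)$ is the sample size needed by the score matching estimator. For $n\leq 3$ the conditions $\mlt(G)\leq n$ and $\gcr(G)\leq n$ are equivalent \cite{Betal}. By Laman's theorem \cite{Laman} they are then decided by counting edges in subgraphs, which can be done in polynomial time.
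\end{rem}

\begin{exmp}\label{ex:K66}
Let $G=K_{6,6}$ and $n=5$. The six vectors on one side satisfy a linear relation $\lambda$, and those on the other side satisfy a relation $\mu$. Then $\lambda\mu^T+\mu\lambda^T$ is a stress. Its diagonal is zero, so it is not semidefinite. Stresses of this kind were described by Bolker and Roth \cite{BR}. Blekherman and Sinn \cite{BS} showed that complete bipartite graphs separate $\mlt$ from $\gcr$.
\end{exmp}

\subsection{Thresholds and identity testing}

A \emph{symbolic matrix} is a square matrix
\[
M=A_0+t_1A_1+\cdots+t_kA_k,
\]
where the $A_i$ are integer matrices and the $t_i$ are variables. \emph{Symbolic determinant identity testing} (\SDIT) asks whether $\det M$ is the zero polynomial. By a theorem of Valiant \cite{Valiant} it includes identity testing for all arithmetic formulas. Substituting random numbers solves it quickly, but it is not known to lie in P, or even in NP. Our main result is the following.

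\begin{thm}\label{th:main}
Fix $n\geq 5$. There is a deterministic polynomial-time algorithm that computes from a symbolic matrix $M$ two graphs $J$ and $G$ such that
\[
\det M\equiv 0\quad\Longleftrightarrow\quad \gcr(J)>n\quad\Longleftrightarrow\quad \mlt(G)\leq n .
\]
\end{thm}

Kabanets and Impagliazzo \cite{KI} proved that if \SDIT\ lies in NP, then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no arithmetic formulas of polynomial size over $\mathbb Z$. This gives the last part of the next statement.

\begin{cor}\label{cor:complexity}
Fix $n\geq5$. Under polynomial-time many-one reductions, deciding $\gcr(G)>n$ is equivalent to \SDIT, and \SDIT\ reduces to deciding $\mlt(G)\leq n$. If either of these two graph properties lies in $\mathrm{NP}$, then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no arithmetic formulas of polynomial size over $\mathbb Z$.
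\end{cor}

A combinatorial answer to Dempster's question would be expected to certify that five observations suffice by exhibiting an ordering, a decomposition, or some other object that can be checked in polynomial time. Corollary \ref{cor:complexity} applies to every answer of this kind. Uhler's bound is such a certificate, because $S(G)=0$ can be checked at a single sample. Theorem \ref{th:main} shows that certifying the remaining graphs requires certifying arbitrary determinantal identities.

\subsection{Rigidity and chain graphs}

A central problem of rigidity theory is to extend Laman's theorem from the plane to higher dimensions. Generic rigidity is a special case of identity testing, and it has been studied as a case that one may hope to derandomize \cite{RW}. From dimension four on, it is as hard as the general case.

\begin{cor}\label{cor:rigidity}
Fix $d\geq4$. Generic rigidity of graphs in $\R^d$ can be decided in deterministic polynomial time if and only if \SDIT\ lies in $\mathrm P$. It lies in $\mathrm{NP}\cap\mathrm{coNP}$ if and only if \SDIT\ lies in $\mathrm{NP}$.
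\end{cor}

Undirected graphs are chain graphs without flags, so Theorem \ref{th:main} applies to the models of \cite{DZ}. If flags $i\to j-k$ are allowed, there is a second and more elementary source of hardness. The model of a chain graph $\cH$, in the interpretation of \cite{AMP}, has concentration matrices $(I-\Lambda)\Omega(I-\Lambda)^T$. Here $\Lambda$ is supported on the arrows, and $\Omega$ is positive definite and supported on the diagonal and the undirected edges. Let $\mlt(\cH)$ be the least sample size for which the likelihood is almost surely bounded.

\begin{prop}\label{prop:flags}
Computing $\mlt(\cH)$ for a chain graph $\cH$ is $\mathrm{NP}$-hard.
\end{prop}

Encoding arithmetic in configurations is an old idea, due to von Staudt and Kempe and developed by Mn\"ev \cite{Mnev}. Those constructions put points in special position. We cannot do this, since a sample is generic, so the graph alone must force different coefficients to coincide. We achieve this with the stresses of Example \ref{ex:K66} and the relation between bipartite frameworks and quadrics from \cite{BR}. To pass from $\gcr$ to $\mlt$ we glue cliques along deleted edges, an operation used for semidefinite stresses in \cite{Betal}.

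Two questions remain. Our results say nothing about $n=4$, which corresponds to rigidity in $\R^3$. Also, for $\mlt$ we prove only a lower bound on the complexity. We do not decide whether the threshold of an undirected graph can be computed in randomized polynomial time.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} describes how stresses behave under gluing. In Section \ref{sec:couplings} we introduce couplings, which impose several equations with the same coefficients. In Section \ref{sec:J} we assemble them into the graph $J$. In Section \ref{sec:psd} we construct $G$ and prove Theorem \ref{th:main} and its corollaries. Section \ref{sec:examples} treats chain graphs and gives examples. The couplings are constructed in the Appendix.

\section{Preliminaries}\label{sec:prelim}

In this section we reduce to $n=5$ and collect the linear algebra that we need.

\subsection{Basics of stresses}

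The \emph{cone} over a graph is obtained by adding a vertex adjacent to all others. The following fact is well known, see \cite{Betal}.

\begin{lem}\label{lem:cone}
Passing to the cone increases both $\mlt$ and $\gcr$ by one.
\end{lem}

\begin{proof}
Choose coordinates in $\R^{n+1}$ in which the new vertex has the vector $(0,1)$, and write $x_v=(x'_v,h_v)$ for the other vertices. Let $A=[\,I\ \ {-h}\,]$. Then $K\mapsto A^TKA$ is a bijection from the stresses of the graph at $X'$ to the stresses of its cone at $X$. This map and its inverse preserve semidefiniteness.
\end{proof}

From now on $n=5$, except in Section \ref{sec:examples}. Unless stated otherwise $X$ is \emph{generic}, that is, its entries are algebraically independent over $\Q$. For $A\subseteq V$ define
\[
R_A:=\Big\{\lambda\in\R^A:\ \sum_{v\in A}\lambda_vx_v=0\Big\},
\]
and let $S_A$ be the space of symmetric $A\times A$ matrices whose rows lie in $R_A$. Vectors and matrices are extended by zeros whenever necessary. If $|A|\leq5$, then $R_A=0$. Hence:
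\begin{equation}\label{eq:five}
\text{a row of a matrix in $S_V$ with at most five non-zero entries is zero.}
\end{equation}
If $|A|=6$, then $R_A$ is spanned by a vector $\lambda$ without zero entries, and $S_A$ is spanned by $\lambda\lambda^T$. For $|A|\geq5$ we have
\begin{equation}\label{eq:dim}
\dim S_A=\binom{|A|-4}{2}=\binom{|A|}{2}-(4|A|-10).
\end{equation}

A \emph{strain} of $G$ is a matrix $\omega=XY^T+YX^T$, with $Y\in\R^{V\times5}$, that vanishes on the diagonal and on the edges of $G$. Thus $\omega_{vw}=\langle x_v,y_w\rangle+\langle y_v,x_w\rangle$, and we call $y_v$ the \emph{velocity} of $v$. The matrices $XY^T+YX^T$ form the orthogonal complement of $S_V$. So the space of strains is
\begin{equation}\label{eq:strains}
\cE(G)=(L_G+S_V)^\perp .
\end{equation}

\subsection{Gluing}

\begin{lem}\label{lem:split}
Let $B\subseteq A\subseteq V$ and $K\in S_V$. If the rows of $K$ indexed by $B$ are supported on $A$, then some matrix in $S_A$ agrees with $K$ in these rows.
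\end{lem}

\begin{proof}
Let $\varepsilon_v$ be the coordinate functionals on $R_A$, and let $\rho_b\in R_A$ be the row of $K$ indexed by $b\in B$. The elements of $S_A$ are the matrices $(\beta(\varepsilon_v,\varepsilon_w))$, where $\beta$ is a symmetric bilinear form on $R_A^*$. We need a form with $\beta(\varepsilon_b,\varepsilon)=\varepsilon(\rho_b)$ for all $b\in B$ and all $\varepsilon$. This prescription is symmetric on the $\varepsilon_b$, so it extends to a symmetric form provided that it is well defined.

Suppose that $\sum_{b\in B}c_b\varepsilon_b=0$, and put $\rho=\sum_b c_b\rho_b$. We must show that $\rho=0$. If $|A\setminus B|\geq5$, then the $\varepsilon_b$ are linearly independent and $c=0$. Otherwise, for $b'\in B$ the symmetry of $K$ gives $\varepsilon_{b'}(\rho)=\sum_bc_b\varepsilon_b(\rho_{b'})=0$. So $\rho\in R_{A\setminus B}=0$.
\end{proof}

A \emph{piece} is a graph $H$ with a set $T$ of pairwise non-adjacent vertices, called \emph{terminals}. Its other vertices are \emph{inner}. We write $S(H,T)$ for the space of stresses of the graph obtained from $H$ by making $T$ a clique. To \emph{attach} a piece to a graph $G_0$ is to identify its terminals with distinct vertices of $G_0$. Different pieces always have different inner vertices.

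\begin{lem}\label{lem:glue}
Let $G$ be obtained by attaching pieces $(H_i,T_i)$ to a graph $G_0$ on $V_0$. The stresses of $G$ are exactly the sums
\[
K_0+\sum_iK_i,\qquad K_0\in S_{V_0},\quad K_i\in S(H_i,T_i),
\]
that vanish on the non-edges of $G_0$.
\end{lem}

\begin{proof}
Such a sum is clearly a stress. Conversely, let $K\in S(G)$. By Lemma \ref{lem:split} some $K_i\in S_{V(H_i)}$ agrees with $K$ in the inner rows of $H_i$, and then $K_i\in S(H_i,T_i)$. All inner rows of $K-\sum_iK_i$ vanish, so this matrix lies in $S_{V_0}$.
\end{proof}

\section{Couplings}\label{sec:couplings}

An edge $vw$ imposes the single equation $\omega_{vw}=0$ on strains. We want pieces that impose several equations with a common vector of coefficients.

\begin{defn}\label{def:coupling}
Let $P$ and $Q$ be disjoint non-empty sets, each with at most three elements. A \emph{$(P,Q)$-coupling} is a piece $H$ with terminals $T=P\cup Q$ that has the following property. For generic $X$ there are a vector $\lambda\in\R^P$ without zero entries and a linear map $b\mapsto K_b$ from $\R^Q$ to $S(H,T)$ such that
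\begin{itemize}
\item[(a)] $K_b$ has zero diagonal, and its $T\times T$ block is $\lambda b^T+b\lambda^T$;
\item[(b)] every element of $S(H,T)$ is the sum of some $K_b$ and an element of $S_T$.
\end{itemize}
The \emph{equations} of the coupling are
\begin{equation}\label{eq:coupling}
\sum_{v\in P}\lambda_v\,\omega_{vw}=0\qquad\text{for } w\in Q .
\end{equation}
\end{defn}

We have no control over the value of $\lambda$. All that matters is that it does not depend on $w$.

\begin{prop}\label{prop:couplings}
There are $(P,Q)$-couplings for $|P|=2$ and $|Q|\leq3$, and for $|P|=|Q|=3$.
\end{prop}

These four graphs are constructed in the Appendix. The next lemma describes what happens when they are attached.

\begin{lem}\label{lem:attach}
Let $J$ be obtained by attaching couplings to a graph $J_0$ with $S(J_0)=0$. Then $J$ has no non-zero positive semidefinite stress. Moreover, $S(J)\neq0$ if and only if the left-hand sides of \eqref{eq:coupling}, taken over all the couplings, are linearly dependent as functions on $\cE(J_0)$.
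\end{lem}

\begin{proof}
Let $V_0$ be the vertex set of $J_0$. By Lemma \ref{lem:glue} and property (b), the stresses of $J$ are the sums $K=K_0+\sum_iK_{b_i}$, with $K_0\in S_{V_0}$, that vanish on the non-edges of $J_0$. If all $b_i$ are zero, then $K\in S(J_0)=0$.

Suppose that $b_i\neq0$. Then $K_{b_i}$ is non-zero and has zero diagonal. Since $|T_i|\leq 6$, it does not lie in $S_{T_i}$, so it has a non-zero inner row. This is also a row of $K$, and its diagonal entry is zero. Hence $K$ is non-zero and is not semidefinite.

Finally, given the vectors $b_i$, a suitable $K_0$ exists if and only if
\[
\sum_i(\lambda_ib_i^T+b_i\lambda_i^T)\in L_{J_0}+S_{V_0},
\]
where $\lambda_i$ is the vector of the $i$-th coupling. By \eqref{eq:strains} this says that $\sum_i\lambda_i^T\omega\,b_i=0$ for all $\omega\in\cE(J_0)$.
\end{proof}

\section{The graph of a symbolic matrix}\label{sec:J}

\subsection{A normal form}

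\begin{defn}
A \emph{coloured system} has equally many unknowns $\xi_p$ and equations $e$. Each unknown has a colour $\col(p)\in\{1,2,3\}$. Each equation has a type $\tau(e)\in\{0,\ldots,k\}$ and involves a non-empty set $U_e$ of unknowns with distinct colours. The set $E_p$ of equations that involve $\xi_p$ has one, two or three elements. Given vectors $\mu^0,\ldots,\mu^k\in\R^3$, equation $e$ reads
\begin{equation}\label{eq:system}
\sum_{p\in U_e}\mu^{\tau(e)}_{\col(p)}\,\xi_p=0 .
\end{equation}
The system is \emph{singular} if it has a non-zero solution for generic $\mu^0,\ldots,\mu^k$.
\end{defn}

\begin{lem}\label{lem:normal}
From a symbolic matrix $M$ one can compute in polynomial time a coloured system that is singular if and only if $\det M\equiv0$.
\end{lem}

\begin{proof}
After rescaling the unknowns of each colour we may assume that $\mu^0=(1,1,1)$. The ratios $t_i=\mu^i_1/\mu^i_2$, for $i=1,\ldots,k$, are then algebraically independent.

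Let $M$ have size $r$. Start with a vector $\eta$ of $r$ unknowns of colour $1$. We add further unknowns one at a time, each with one equation that defines it in terms of earlier ones. A two-term equation of type $0$ defines $-\xi$ in either colour different from that of $\xi$. So in at most three steps we obtain a new unknown equal to $\xi$ or to $-\xi$, as we wish, in any prescribed colour. A three-term equation of type $0$ defines $-\xi-\xi'$. A two-term equation of type $i$ defines $-t_i\xi$ in colour $2$ from $\xi$ in colour $1$.

Thus we can copy, negate, add, and multiply by $t_i$. We multiply by integers through repeated doubling and addition. In polynomially many steps we obtain $r$ unknowns equal to the entries of $M\eta$, and we add $r$ one-term equations that set them to zero. By inserting copies we ensure that every entry of $\eta$ is used, and that every unknown is used at most twice apart from its defining equation. The result is a coloured system whose solutions correspond to the kernel of $M(t_1,\ldots,t_k)$.
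\end{proof}

\subsection{The graph $J$}

Fix a coloured system. We first build a graph $J_0$. Its \emph{ground} $\Gamma$ consists of a clique $\{o,g_1,g_2,g_3\}$ and, for each type $\tau$, a set $Z_\tau$ of three vertices adjacent to $o,g_1,g_2,g_3$. For each unknown $\xi_p$ add an isolated vertex $p$. For each equation add three vertices $e,e',e''$. Join $e'$ and $e''$ to all vertices of $Z_{\tau(e)}$, and join $e$ to $g_j$ for each colour $j$ that does not occur in $U_e$.

The graph $J$ is obtained from $J_0$ by attaching
\begin{itemize}
\item[(C1)] an $(\{o,e\},U_e)$-coupling for each equation $e$;
\item[(C2)] a $(\{p,g_{\col(p)}\},E_p)$-coupling for each unknown $\xi_p$;
\item[(C3)] an $(\{e,e',e''\},\{g_1,g_2,g_3\})$-coupling for each equation $e$.
\end{itemize}
The coefficients $\mu^\tau$ will be stored in the plane $\Pi_\tau\subseteq\R^5$ orthogonal to the three vectors of $Z_\tau$. Any number of vertices can be joined to $Z_\tau$, but each of them can move only along its own line in $\Pi_\tau$. The coupling (C3) adds two such lines and so recovers the whole plane.

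\begin{thm}\label{th:J}
For generic $X$ the graph $J$ has no non-zero positive semidefinite stress. It has a non-zero stress if and only if the coloured system is singular.
\end{thm}

\begin{proof}
In the order of construction, each vertex of $J_0$ has at most four earlier neighbours. Applying \eqref{eq:five} in the reverse order gives $S(J_0)=0$. So Lemma \ref{lem:attach} applies, and it remains to decide when the equations of the couplings are dependent on $\cE(J_0)$.

The ground has $4|\Gamma|-10$ edges and no stress. By \eqref{eq:dim} and \eqref{eq:strains}, every strain therefore vanishes on $\Gamma\times\Gamma$. Since the vectors of $\Gamma$ span $\R^5$, the velocities on $\Gamma$ are those of $XA$ for some skew-symmetric matrix $A$. Subtracting $XA$ from $Y$ does not change the strain, so we may assume that all velocities on $\Gamma$ are zero.

Put $\pi(y)=(\langle y,x_{g_j}\rangle)_{j=1}^3$. This map is injective on $\Pi_\tau$. The image $\pi(\Pi_\tau)$ is the plane orthogonal to $\mu^\tau$, where $\mu^\tau$ lists the coefficients of $x_{g_1},x_{g_2},x_{g_3}$ in the linear relation on $Z_\tau\cup\{g_1,g_2,g_3\}$. We can prescribe $\mu^\tau$ by moving one vector of $Z_\tau$. So for generic $X$ the vectors $\mu^0,\ldots,\mu^k$ are generic up to scaling.

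The velocity of $e'$ is $s'_eu'_e$, where $s'_e\in\R$ is arbitrary and $u'_e$ spans $\Pi_{\tau(e)}\cap x_{e'}^\perp$. In the same way the velocity of $e''$ is $s''_eu''_e$. The five vectors of $Z_{\tau(e)}\cup\{e',e''\}$ are independent, so $u'_e,u''_e$ is a basis of $\Pi_{\tau(e)}$. The equations of the couplings involve only the quantities
\begin{equation}\label{eq:coordinates}
s'_e,\quad s''_e,\quad \omega_{op},\qquad\text{and}\qquad \omega_{ep},\quad \omega_{e\,g_{\col(p)}}\quad\text{for }p\in U_e .
\end{equation}
These can be prescribed independently. Indeed, $x_e,x_{g_1},x_{g_2},x_{g_3}$ are independent, so we can first choose $y_e$ to give the required values $\omega_{eg_j}$. The vectors $x_p$, $x_o$ and $x_e$ for $e\in E_p$ are also independent, since there are at most five of them. So we can then choose $y_p\perp x_p$ to give the required values $\omega_{op}$ and $\omega_{ep}$.

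Let $N$ be the number of equations of the coloured system, and let $N'=\sum_e|U_e|$. There are $3N+2N'$ quantities in \eqref{eq:coordinates}, and the couplings give $N'+N'+3N$ equations. Hence these equations are dependent if and only if they have a non-zero solution in the quantities \eqref{eq:coordinates}.

The equations of (C1) and (C2) read
\[
\omega_{ep}=\rho_e\,\omega_{op}\qquad\text{and}\qquad\omega_{e\,g_{\col(p)}}=\sigma_p\,\omega_{ep}\qquad\text{for }p\in U_e,
\]
where $\rho_e\neq0$ depends only on $e$ and $\sigma_p\neq0$ depends only on $p$. Their solutions are parametrized by the numbers $\xi_p:=\sigma_p\omega_{op}$. The vector $w_e=(\omega_{eg_j})_{j=1}^3$ then has the entry $\rho_e\xi_p$ in position $\col(p)$ for each $p\in U_e$. Its other entries are zero because they belong to edges of $J_0$. The equations of (C3) read
\[
\lambda_e\,w_e+\lambda_{e'}s'_e\,\pi(u'_e)+\lambda_{e''}s''_e\,\pi(u''_e)=0 ,
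\]
with $\lambda_e,\lambda_{e'},\lambda_{e''}\neq0$. They can be solved for $s'_e,s''_e$ if and only if $w_e\perp\mu^{\tau(e)}$, and the solution is then unique. After division by $\rho_e$, this condition is \eqref{eq:system}. So the solutions correspond linearly and bijectively to those of the coloured system.
\end{proof}

\section{Positive semidefinite stresses}\label{sec:psd}

The stresses of $J$ are not semidefinite, so they do not affect the MLE. However, each of them leaves $J$ with one more strain than an edge count predicts. We now impose generic equations on the strains, one more than the predicted number. If $J$ has no stress, these equations are dependent, and the dependency can be made semidefinite. If $J$ has a stress, they are independent.

\begin{prop}\label{prop:psd}
From any graph $J$ one can compute in polynomial time a graph $G\supseteq J$ with the following properties.
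\begin{itemize}
\item[(a)] If $\gcr(J)\leq5$, then $\mlt(G)>5$.
\item[(b)] If $\gcr(J)>5$, then $S(G)=S(J)$ for generic $X$.
\end{itemize}
\end{prop}

\begin{proof}
Write $J=(U,E)$. After adding isolated vertices we may assume that $|U|\geq6$ and $q:=4|U|-9-|E|\geq2$. Let $F=\{v_1w_1,\ldots,v_\ell w_\ell\}$ be the set of non-edges of $J$, and let $W\subseteq\R^F$ be the image of $S_U$ under restriction to $F$. The kernel of this restriction is $S(J)$, so \eqref{eq:dim} gives
\begin{equation}\label{eq:codim}
\dim(\R^F/W)=q-1+\dim S(J).
\end{equation}

\emph{The construction.} A \emph{strip} consists of new vertices $z_1,\ldots,z_{3\ell}$ and the triples
\[
\{z_i,z_{i+1},z_{i+2}\},\qquad\{z_{3j-2},z_{3j},v_j\},\qquad\{z_{3j},v_j,w_j\},
\]
for $1\leq i\leq3\ell-2$ and $1\leq j\leq\ell$. A \emph{side} is a pair contained in one of these triples. Each element of $F$ is a side of exactly one triple of the strip. Every other side lies in one or in two triples, and we call it \emph{free} or \emph{shared} accordingly. The triples of a strip, linked along the shared sides, form a tree.

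To obtain $G$, add $q$ strips to $J$ and make all free sides edges. Then, for each triple $t$, add three new vertices adjacent to each other and to the vertices of $t$. Let $\lambda_t$ be a non-zero linear relation on these six vertices.

\emph{The stresses of $G$.} By Lemma \ref{lem:glue} every stress has the form
\begin{equation}\label{eq:sum}
K=K_0+\sum_tc_t\lambda_t\lambda_t^T,
\end{equation}
where $K_0X=0$ and $K_0$ is supported on $U$ and the vertices $z_i$ of the strips. In the row of $z_i$, the off-diagonal entries of $K_0$ vanish outside the sides. At most four sides join $z_i$ to $U\cup\{z_1,\ldots,z_{i-1}\}$. So \eqref{eq:five} and downward induction on $i$ show that $K_0\in S_U$. Conversely, a sum \eqref{eq:sum} with $K_0\in S_U$ is a stress if and only if it vanishes on $F$ and on the shared sides.

Each shared side fixes the ratio of two coefficients $c_t$. Since the triples form a tree, the coefficients of the $h$-th strip are determined up to one common factor $\theta_h$. Let $\theta_h\gamma_h\in\R^F$ be the contribution of this strip to the entries of $K$ on $F$. The remaining condition is
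\begin{equation}\label{eq:balance}
K_0|_F+\theta_1\gamma_1+\cdots+\theta_q\gamma_q=0 .
\end{equation}

\emph{Prescribing the vectors $\gamma_h$.} Keep the vectors of $U$ and of all $z_i$ fixed and generic. We claim that the other vertices can be placed so that the coefficients $c_t=1$ satisfy the conditions on the shared sides, and so that the $\gamma_h$ are any prescribed vectors without zero entries.

For each triple we choose non-zero numbers on its three sides. We require that their product is positive, that the two numbers on a shared side are opposite, and that the numbers on $F$ are the prescribed ones. To do this, root the tree at the free side $z_1z_2$ and work from the leaves to the root. In each triple choose last the number on the side facing the root, giving it the sign that makes the product positive.

Three numbers with positive product can be written as $\alpha_a\alpha_b$, $\alpha_a\alpha_c$, $\alpha_b\alpha_c$, where $t=\{a,b,c\}$ and $\alpha\in\R^t$. Place two of the three new vertices of $t$ at generic vectors $x,x'$, and the third at $-x-x'-\sum_{v\in t}\alpha_vx_v$. The six vectors span $\R^5$, and their relation is $\lambda_t=(\alpha,1,1,1)$. This proves the claim.

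\emph{Proof of (b).} By \eqref{eq:codim} we have $\dim(\R^F/W)\geq q$. The lines $\R\gamma_h$ depend rationally on $X$. By the claim they are independent modulo $W$ at some $X$, and hence at every generic $X$. So \eqref{eq:balance} forces $\theta_1=\cdots=\theta_q=0$, and $K=K_0$ is a stress of $J$.

\emph{Proof of (a).} Now $\dim(\R^F/W)=q-1$. Choose a positive semidefinite $K_0\in S_U$ of rank $|U|-5$. Choose $\gamma_1,\ldots,\gamma_{q-1}$ in general position and put
\[
\gamma_q=-K_0|_F-\gamma_1-\cdots-\gamma_{q-1}.
\]
These vectors have no zero entries and span $\R^F/W$. Let $X^0$ be a sample given by the claim.

For $X$ near $X^0$, consider the linear map that sends $(K_0,(c_t))$, with $K_0\in S_U$, to the entries of \eqref{eq:sum} on $F$ and on the shared sides. At $X^0$ this map is surjective. Indeed, any values on the shared sides can be reached by solving along the trees, and the entries on $F$ can then be corrected by $W$ and the $\gamma_h$. The space $S_U$ and the vectors $\lambda_t$ vary continuously near $X^0$, and therefore so does the kernel of the map. At $X^0$ the kernel contains a point where $K_0$ is positive definite on $R_U$ and all $c_t$ are positive. The same then holds for all nearby $X$. So $G$ has a non-zero positive semidefinite stress on an open set of samples, and $\mlt(G)>5$.
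\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Lemma \ref{lem:cone} we may assume that $n=5$. Lemma \ref{lem:normal} and Theorem \ref{th:J} give a graph $J$ with $\gcr(J)>5$ if and only if $\det M\equiv0$. The couplings are four fixed graphs, so $J$ is computed in polynomial time. Let $G$ be the graph of Proposition \ref{prop:psd}. If $\det M\not\equiv0$, then $\mlt(G)>5$ by part (a). If $\det M\equiv0$, then by part (b) every stress of $G$ at a generic sample is a stress of $J$. By Theorem \ref{th:J} no non-zero one is positive semidefinite, so $\mlt(G)\leq5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complexity}]
Only the reduction from $\gcr(G)>n$ to \SDIT\ remains. Let $A(X)$ be the matrix of the map $K\mapsto KX$ on $L_G$. Its entries are linear in $X$. It has a non-zero kernel for every real $X$ if and only if
\[
\det\begin{bmatrix}I&A(X)\\A(X)^T&0\end{bmatrix}=\pm\det\big(A(X)^TA(X)\big)
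\]
is the zero polynomial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
A graph on $m\geq d+1$ vertices is rigid in $\R^d$ if and only if its rigidity matrix has generic rank $r=dm-\binom{d+1}2$. An integer configuration of polynomial bit size certifies this, so rigidity lies in NP. Add $\binom{d+1}{2}$ rows of new variables to the rigidity matrix. The result has independent columns exactly when the graph is rigid. As in the previous proof, this reduces non-rigidity to \SDIT, and both ``if'' statements follow.

For the converses take $J$ from Theorem \ref{th:main} with $n=d+1$. Let $B$ be an inclusion-minimal set of non-edges such that $J+B$ is rigid. The rank of $J$ in the rigidity matroid is $r-|B|$. By Remark \ref{rem:GS}, $\det M\equiv0$ if and only if $|E(J)|+|B|>r$. A polynomial-time test for rigidity finds such a set $B$ by deleting edges from the complete graph one at a time. If non-rigidity lies in NP, we can instead guess $B$, together with certificates that $J+B$ is rigid and that $J+B-f$ is not rigid for any $f\in B$.
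\end{proof}

\section{Chain graphs and small examples}\label{sec:examples}

We begin with the chain graphs that prove Proposition \ref{prop:flags}. Let $G$ be a graph with $m$ vertices and clique number $k$. Let $G'$ be its cone, with apex $0$. Let $\cH$ be obtained from $G'$ by adding $m$ new vertices, each with a single arrow to $0$. Computing the clique number is NP-hard, so it suffices to prove the following.

\begin{lem}
We have $\mlt(\cH)=m+k+1$.
\end{lem}

\begin{proof}
The contribution of the parents of $0$ to the likelihood is almost surely bounded. Let $D\subseteq\R^n$ be the span of their vectors. Up to constants, the rest of the log-likelihood is
\[
n\log\det\Omega-\tr(\Omega X_yX_y^T),\qquad \Omega\in L_{G'}\text{ positive definite},\quad y\in x_0+D .
\]
Here $X_y$ has the row $y$ at the apex and the rows $x_v$ at the vertices of $G$.

Let $n\leq m+k$, and let $C$ be a largest clique of $G$. Almost surely some $y\in x_0+D$ lies in the span of the vectors of $C$. Then $G'$ has a positive semidefinite stress of rank one at $X_y$, and the likelihood is unbounded.

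Now let $n=m+k+1$. Almost surely the vectors of $G$ are independent, and $D'=D+\R x_0$ has dimension $m+1$ and meets the span of each clique of $G$ only in zero. Let $y\in D'$ be a unit vector. The rows of $X_y$ satisfy at most one relation $\lambda$ up to scaling. Its support is not a clique of $G'$, so $\lambda\lambda^T\notin L_{G'}$. Hence $G'$ has no non-zero stress at $X_y$. By compactness there is $\epsilon>0$ such that $\tr(\Omega X_yX_y^T)\geq\epsilon\tr\Omega$ for all unit vectors $y\in D'$ and all positive semidefinite $\Omega\in L_{G'}$. So the displayed function is bounded above uniformly in such $y$. Replacing $y$ by $sy$ changes its supremum over $\Omega$ by $-2n\log|s|$. Since $x_0+D$ is bounded away from zero, the likelihood is bounded.
\end{proof}

We close with two illustrations of the main construction and a remark on its limits.

\begin{exmp}
Take two unknowns, of colours $1$ and $2$, and two equations that involve both. Let the available types be $0$ and $1$. If both equations have type $0$, the system is singular, so $\gcr(J)>5$ and $\mlt(G)\leq5$. If the types differ, then $\gcr(J)\leq5$ and $\mlt(G)>5$. The two graphs $J$ differ only in six edges, which are moved from $Z_0$ to $Z_1$.
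\end{exmp}

\begin{exmp}
The matrix
\[
M=\begin{bmatrix}0&t_1&t_2\\-t_1&0&t_3\\-t_2&-t_3&0\end{bmatrix}
\]
has determinant zero, although its support contains a perfect matching. The corresponding graph $J$ is dependent in $\R^4$ because the two terms $\pm t_1t_2t_3$ cancel. Changing one sign in $M$ gives an independent graph.
\end{exmp}

\begin{rem}
The sample size five enters through Lemma \ref{lem:core} below, which uses all $15$ dimensions of the space of symmetric $5\times5$ matrices. For $n=4$ the coupling with $|P|=|Q|=2$ would be built from $K_{5,6}$ and would need $13$ independent symmetric $4\times4$ matrices. There are only $10$, so the construction does not work for $n=4$.
\end{rem}

\appendix

\section{Proof of Proposition \ref{prop:couplings}}

Let $C\supseteq P$ and $D\supseteq Q$ be disjoint sets with $|C|=6$ and $|D|=5+|Q|$. Let $B(P,Q)$ be the complete bipartite graph between $C$ and $D$ with the edges between $P$ and $Q$ removed. It is a piece with terminals $T=P\cup Q$. Let $\tilde\lambda$ span $R_C$, and let $\lambda$ be its restriction to $P$. Every $b\in\R^Q$ has a unique extension $\tilde b\in R_D$. The matrices
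\[
K_b:=\tilde\lambda\tilde b^T+\tilde b\tilde\lambda^T
\]
satisfy condition (a) of Definition \ref{def:coupling}. Condition (b) may fail, because a stress can also use the pairs inside $P$ and inside $Q$. The next lemma says how far these entries must be restricted.

\begin{lem}\label{lem:core}
Let $K\in S(B(P,Q),T)$. Then $K=K_b$ for some $b$ in each of the following cases.
\begin{itemize}
\item[(i)] $|P|=2$ and $|Q|\leq2$.
\item[(ii)] $|P|=2$, $|Q|=3$, and the $Q\times Q$ block of $K$ is diagonal.
\item[(iii)] $|P|=|Q|=3$, the $Q\times Q$ block of $K$ is diagonal, and the $P\times P$ block agrees off the diagonal with $c\,\nu\nu^T$ for some $c\in\R$. Here $\nu\in\R^P$ has no zero entries and is a rational function, over $\Q$, of the vectors of $P$ and of vertices outside $C\cup D$.
\end{itemize}
In case (iii) we also have $c=0$.
\end{lem}

\begin{proof}
Split $X$ and $K$ into blocks according to $C$ and $D$. From $KX=0$ we get
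\begin{equation}\label{eq:quadric}
X_C^TK_{CC}X_C=-X_C^TK_{CD}X_D=X_D^TK_{DD}X_D .
\end{equation}
This is a linear relation among at most $15$ symmetric $5\times5$ matrices, and we show that they are independent. Matrices of the form $xx^T$ span the whole space. So an independent family of fewer than $15$ matrices stays independent when we add $x_vx_v^T$ for a vertex $v$ on which the family does not depend.

In case (i) the terminals contribute bases of the symmetric squares of the spans of $P$ and of $Q$. These are at most six matrices, and they are independent because the vectors of $T$ are. There are nine further vertices.

In case (ii) the set $P$ contributes three independent matrices. Each of the twelve other vertices contributes only $x_vx_v^T$.

In case (iii) put $z=\sum_{v\in P}\nu_vx_v$. The set $P$ contributes $zz^T$, with coefficient $c$, and the three matrices $x_vx_v^T$. These four are independent because $\nu$ has no zero entries. Each of the eleven other vertices contributes only $x_vx_v^T$, and $z$ does not depend on any of them.

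So all coefficients in \eqref{eq:quadric} vanish, which gives $K_{CC}=0$ and $K_{DD}=0$. The columns of $K_{CD}$ then lie in $R_C$ and its rows lie in $R_D$. Hence $K=K_b$.
\end{proof}

We now construct the couplings in three steps. In Steps II and III we attach pieces to the terminals and to some new, starred vertices, with no edges among any of these. We apply Lemma \ref{lem:glue} with $G_0$ equal to a clique on $T$ together with the isolated starred vertices. The summands from condition (b) of the smaller couplings are absorbed into $K_0$. Note that the matrix $K_b$ of a $(P,Q)$-coupling vanishes on $P\times P$ and on $Q\times Q$.

\subsection*{I. The case $|P|=2$ and $|Q|\leq2$}
By Lemma \ref{lem:core}(i), the piece $B(P,Q)$ is a coupling.

\subsection*{II. The case $|P|=2$ and $|Q|=3$}
Write $Q=\{w_1,w_2,w_3\}$ and take new vertices $Q^*=\{w_1^*,w_2^*,w_3^*\}$. Attach $B(P,Q^*)$. For each $j$ attach a $(\{w_j,w_j^*\},P)$-coupling from Step I, and call its coefficients $(\beta_j,\beta_j^*)$. Let $H$ be the resulting piece. Every element of $S(H,T)$ has the form
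\[
K_0+K'+\sum_jK_{a_j},
\]
where $K_0\in S_{T\cup Q^*}$, the matrix $K'$ belongs to the piece $B(P,Q^*)$, and $a_j\in\R^P$.

This sum vanishes on $Q^*\times Q$, and so do all its terms other than $K_0$. Hence the rows of $K_0$ indexed by $Q^*$ are supported on the five vertices of $P\cup Q^*$. They vanish by \eqref{eq:five}, so $K_0\in S_T$. It follows that the $Q^*\times Q^*$ block of $K'$ is diagonal. Lemma \ref{lem:core}(ii) gives $K'=K_{b^*}$ for some $b^*\in\R^{Q^*}$.

The only remaining conditions are on $P\times Q^*$. They read $b_j^*\lambda+\beta_j^*a_j=0$, so they determine the $a_j$ from an arbitrary $b^*$. The matrix $K'+\sum_jK_{a_j}$ has zero diagonal. Its $T\times T$ block is $\lambda b^T+b\lambda^T$, where $b_j=-\beta_jb_j^*/\beta_j^*$. So $H$ is a $(P,Q)$-coupling.

\subsection*{III. The case $|P|=|Q|=3$}
Write $P=\{v_1,v_2,v_3\}$ and $Q=\{w_1,w_2,w_3\}$, and take new copies $P^*$ and $Q^*$ of these sets. Attach $B(P^*,Q^*)$, and call its vector $\lambda^*$. Using Step II, attach a $(\{w_j,w_j^*\},P^*)$-coupling with coefficients $(\beta_j,\beta_j^*)$ for each $j$, and a $(\{v_i,v_i^*\},Q)$-coupling with coefficients $(\alpha_i,\alpha_i^*)$ for each $i$. Let $H$ be the resulting piece. Every element of $S(H,T)$ has the form
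\[
K_0+K'+\sum_jK_{a_j}+\sum_iK_{d_i},
\]
where $K_0\in S_{T\cup P^*\cup Q^*}$, the matrix $K'$ belongs to the piece $B(P^*,Q^*)$, and $a_j\in\R^{P^*}$, $d_i\in\R^Q$.

As in Step II, the rows of $K_0$ indexed by $Q^*$ are supported on $P^*\cup Q^*$. By Lemma \ref{lem:split} they are rows of a matrix in $S_{P^*\cup Q^*}$. We move that matrix from $K_0$ to $K'$, and so we may assume that these rows vanish. Then the $Q^*\times Q^*$ block of $K'$ is diagonal.

The rows of $K_0$ indexed by $P^*$ are now supported on $P^*\cup Q$. By Lemma \ref{lem:split} they are rows of $c\,\nu\nu^T$, where $\nu$ spans $R_{P^*\cup Q}$ and is normalized to have one entry equal to $1$. So the $P^*\times P^*$ block of $K'$ agrees with that of $-c\,\nu\nu^T$ off the diagonal. The vertices of $Q$ lie outside $B(P^*,Q^*)$, so Lemma \ref{lem:core}(iii) applies. It gives $c=0$ and $K'=K_{b^*}$. In particular $K_0\in S_T$.

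The only remaining conditions are on $P^*\times Q^*$ and on $P^*\times Q$. The former read $b_j^*\lambda^*+\beta_j^*a_j=0$. With $b_j=-\beta_jb_j^*/\beta_j^*$, the latter then read $\lambda_i^*b+\alpha_i^*d_i=0$. These equations determine the $a_j$ and the $d_i$ from an arbitrary $b^*$. The sum of all terms other than $K_0$ has zero diagonal. Its $T\times T$ block is $\lambda b^T+b\lambda^T$, where $\lambda_i=-\alpha_i\lambda_i^*/\alpha_i^*\neq0$. So $H$ is a $(P,Q)$-coupling, and the proof is complete. \qed

\end{document}
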